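\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bA}{\mathbf A}
\newcommand{\bH}{\mathbf H}
\newcommand{\bS}{\mathbf S}
\newcommand{\bL}{\mathbf L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\mf}{\mathfrak}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fz}{\mathfrak z}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
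\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Symmetric and Rigidly Symmetric Lie Groups]{On Symmetric and Rigidly Symmetric Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A locally compact group $G$ is symmetric if $L^1(G)$ is a symmetric Banach $*$-algebra, and rigidly symmetric if $L^1(G)\hat\otimes\cA$ is symmetric for every $C^*$-algebra $\cA$. We determine all Lie groups with either property, with no restriction on the number of connected components. Each property holds exactly when the group of components is FC-hypercentral and certain coadjoint stabilisers, taken in a connected hull of the adjoint group, have only eigenvalues of modulus one along the orbits.

It follows that symmetry implies rigid symmetry for every locally compact group which is a Lie group modulo a compact normal subgroup. In particular the $ax+b$ group is rigidly symmetric.
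\end{abstract}

\maketitle

\section{Introduction}

Wiener's lemma \cite{Wie} says that if convolution by a summable sequence is invertible on $l^2(\ZZ)$, then the inverse is again such a convolution. Bochner and Phillips \cite{BP} showed that the terms of the sequence may be operators. On a non-commutative group these two statements lead to two notions.

\begin{defi}
A Banach $*$-algebra is \emph{symmetric} if every element $a^*a$ has non-negative spectrum. A locally compact group $G$ is \emph{symmetric} if $L^1(G)$ is. It is \emph{rigidly symmetric} if $L^1(G,\cA)=L^1(G)\hat\otimes\cA$ is symmetric for every $C^*$-algebra $\cA$.
\end{defi}

Applications usually need the stronger notion. It is the hypothesis behind the inversion theorems for convolution dominated matrices in \cite{FGL}. Fendler and Leinert \cite{FL} obtain such theorems for non-discrete groups which are rigidly symmetric in the discrete topology, and \cite{FJM} treats Fell bundles under the same assumption. Two questions are left open in \cite{FL}. The first, which goes back to Leptin and Poguntke \cite{LP,Po92}, is whether symmetric groups are rigidly symmetric. The second is whether this holds at least for the $ax+b$ group, which is symmetric by \cite{Le77}. Behind both stands the problem of determining the symmetric groups.

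Among connected solvable Lie groups both symmetry and non-symmetry occur \cite{LP}. Poguntke \cite{Po80,Po83} showed that an exponential group is symmetric exactly when it satisfies a condition on coadjoint stabilisers due to Boidol \cite{Bo}, and he went on to solvable Lie groups in \cite{Po85}. Compactly generated groups of polynomial growth are symmetric \cite{Lu79,Lo}, and nilpotent groups are rigidly symmetric \cite{Po92}. The symmetric discrete groups were determined recently. A group is \emph{FC-hypercentral} if each of its non-trivial quotients has a finite conjugacy class other than $\{e\}$. This property passes to subgroups and quotients.

\begin{thm}[Omland \cite{Om}]\label{thm:omland}
A discrete group is symmetric if and only if it is FC-hypercentral.
\end{thm}

We settle both the classification and the question of rigid symmetry for all Lie groups. The group $G/G_0$ of components may be any discrete group. Symmetry then cannot be read off from $G_0$ and $G/G_0$, nor from the way in which the coadjoint stabilisers in $G$ act on the orbits (Example \ref{ex:heis}). The stabilisers have to be taken in another group.

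\begin{defi}\label{def:hull}
Let $G$ be a Lie group with Lie algebra $\fg$. Let $\bA=\bA(G)$ be the identity component, in the usual topology, of the Zariski closure of $\Ad(G)$ in $GL(\fg)$. The \emph{hull} $\bH=\bH(G)$ is the intersection of the kernels of all continuous homomorphisms $\bA\to\RR$ which vanish on $\Ad(G)\cap\bA$.
\end{defi}

Let $T$ be the maximal compact subgroup of the nilradical of $G_0$. It is a torus, central in $G_0$ and normal in $G$. The stabiliser $G_\tau$ of a character $\tau$ of $T$ is an open subgroup. For $f\in\fg^*$ put $\fg_f=\{X\in\fg: f([X,\fg])=0\}$.

\begin{defi}\label{def:tame}
A character $\tau$ of $T$ is \emph{tame} if the following holds. Whenever $f\in\fg^*$ satisfies $\tau(\exp X)=e^{if(X)}$ on the Lie algebra of $T$, and $h\in\bH(G_\tau)$ fixes $f$, all eigenvalues of $h$ on $\fg/\fg_f$ have modulus one.
\end{defi}

\begin{thm}\label{thm:main}
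For a Lie group $G$ the following are equivalent.
\begin{itemize}
\item[(i)] $G$ is symmetric.
\item[(ii)] $G$ is rigidly symmetric.
\item[(iii)] $G/G_0$ is FC-hypercentral and every character of $T$ is tame.
\end{itemize}
\end{thm}

If $T$ is trivial, then (iii) is a condition on all $f\in\fg^*$ and their stabilisers in $\bH(G)$.

\begin{thm}\label{thm:lc}
Let $G$ be a locally compact group with a compact normal subgroup $K$ such that $G/K$ is a Lie group. If $G$ is symmetric, then it is rigidly symmetric.
\end{thm}

By the Gleason--Yamabe theorem this covers all almost connected groups. We make no claim about general totally disconnected groups. The proof has four parts.
\begin{itemize}
\item[(i)] We bound the spectral radius in $L^1(G,\cA)$ by a norm which is a $C^*$-norm along the nilradical and carries an exponential weight across it.
\item[(ii)] For tame $\tau$ we show that, in a corner of any simple module, the characters which make up this weight are implemented by one-parameter groups of measures.
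\item[(iii)] Gaussian averages of these groups absorb the weight. This gives rigid symmetry.
\item[(iv)] If $\tau$ is not tame, we use elements of $G$ to follow the offending stabiliser along an orbit, in general not periodic, in a nilpotent homogeneous space. This gives a matrix over $L^1(G)$ whose spectral radius exceeds its $C^*$-norm.
\end{itemize}
Cutting down by elements which have rank one in representations of the nilradical, and deriving non-symmetry from the exponential weights that then appear, are ideas of Leptin and Poguntke \cite{LP,Po80,Po83}. Other sources are named where they are used. Of Theorem \ref{thm:omland} we use the necessity of FC-hypercentrality.

We write $r(a)$ for the spectral radius and $\|a\|_*$ for the largest $C^*$-seminorm. Convolution is written as a product. A \emph{simple} module is a non-trivial algebraically irreducible one. It is \emph{preunitary} if it admits a bounded injective intertwining map into a $*$-representation. We use the following facts.
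\begin{itemize}
\item[(F1)] A Banach $*$-algebra is symmetric if and only if all its simple modules are preunitary \cite{Le76}. In that case $r(a)\le\|a\|_*$ for all $a$ \cite{Pt}.
\item[(F2)] Symmetry passes to closed $*$-subalgebras and quotients \cite{Pa}, and to matrix algebras \cite{Wic}. Symmetric connected groups are amenable \cite[12.5.18]{Pa}.
\item[(F3)] A connected Lie group for which all $\ad X$ have purely imaginary spectrum has polynomial growth \cite{Gu} and is symmetric \cite{Lu79}.
\end{itemize}

\section{The Hull of the Adjoint Group}

Let $G$ be a Lie group and $N$ a closed connected nilpotent normal subgroup. We call $(G,N)$ a \emph{reduced pair} if $G/G_0$ is FC-hypercentral, $\Ad(G)\subset\bA$, the algebra $\fg/\fn$ is the Lie algebra of a compact group, and $\bA$ acts on $\fg/\fn$ by inner automorphisms.

Suppose that $G_0$ is amenable and $G/G_0$ is FC-hypercentral. Then $G^+=\Ad^{-1}(\bA)$ has finite index in $G$, has the same hull, and forms a reduced pair with the nilradical. Indeed, the Levi factor of $\fg$ is compact, and derivations map the radical into the nilradical.

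In Sections 2 to 4 we fix a reduced pair. Every subgroup of finite index in $\Ad(G)$ is Zariski dense in $\bA$. Put $\fp=\fn+[\fg,\fg]$, so that $\bA$ acts trivially on $\fg/\fp$. The corresponding connected subgroup $P$ is closed. A tilde denotes a simply connected covering group. Thus $\wt P$ is the semidirect product of $\wt N$ and a compact group.

\begin{lem}\label{lem:hull}
Let $\mf a$ be the Lie algebra of $\bA$.
\begin{itemize}
\item[(i)] $\mf a/\ad\fp$ is nilpotent.
\item[(ii)] For each irreducible subquotient of the $\bA$-module $\fg$ there are a Euclidean norm and a homomorphism $\lambda:\bA\to\RR$ with $|hX|=e^{\lambda(h)}|X|$.
\item[(iii)] $\bH$ is connected, and no non-zero continuous homomorphism $\bH\to\RR$ vanishes on $\Ad(G)$.
\item[(iv)] For $\ell\in\fn^*$ the stabiliser $\bH_\ell$ has finitely many components, and $\bH/\bH_\ell\to\bH\ell$ is a homeomorphism.
\item[(v)] If $I\subset N$ is closed, connected and normal in $G$, then $(G/I,N/I)$ is reduced and $\bH(G/I)$ is the image of $\bH$.
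\end{itemize}
\end{lem}

\begin{proof}
(i) We show that a quotient $\mf b$ of $\mf a/\ad\fp$ with trivial centre is zero. Since $[\mf a,\ad\fg]\subset\ad\fp$, the group $G$ acts on $\mf b$ through $G/G_0$. Let $\gamma$ have a finite conjugacy class in the image of $G$. It commutes with a subgroup of finite index, hence with the action of $\bA$, hence with $\ad\mf b$. So $\gamma=1$. By FC-hypercentrality $G$ acts trivially. Then so does $\bA$, and $\mf b=0$.

(ii) By (i) the Levi factor of $\bA$ is compact. The image of $\bA$ in an irreducible representation is therefore reductive with compact semisimple part, and its centre lies in the commuting division algebra. So the image is relatively compact modulo positive scalars.

(iii) Let $\bA^1$ be the common kernel of all continuous homomorphisms $\bA\to\RR$. It is connected, $\bA/\bA^1$ is a vector group, and $\bH/\bA^1$ is the subspace spanned by $\Ad(G)$. So $\bH$ is connected. Being Zariski dense, it has the same commutator subgroup as $\bA$. Since $\bA^1$ is compact modulo the closure of this subgroup, every continuous homomorphism $\bH\to\RR$ comes from a linear form on $\bH/\bA^1$.

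(iv), (v) Let $\mathbf B$ be $\bA_\ell$, or the kernel of the surjection $\bA\to\bA(G/I)$. It has finitely many components, so its image in the vector group $\bA/\bH$ is a subspace. Hence $\mathbf B\cap\bH$ has finitely many components, $\bH\mathbf B$ is closed, and $\bA/\bH\mathbf B$ is a vector group. In the first case it follows that $\bH\ell$ is closed in the locally closed orbit $\bA\ell$, which gives (iv). In the second case it follows that the image of $\bH$ contains $\bH(G/I)$. The reverse inclusion is obtained by pulling back homomorphisms. The conditions for a reduced pair clearly pass to the quotient.
\end{proof}

The finitely many homomorphisms in (ii) are the \emph{exponents}. The numbers $e^{\lambda(h)}$ are the moduli of the eigenvalues of $h$. We write $\lambda(g)=\lambda(\Ad g)$. All exponents vanish on $P$.

For $\ell\in\fn^*$ put $\fg_\ell=\{X\in\fg:\ell([X,\fn])=0\}$ and $\fn_\ell=\fg_\ell\cap\fn$. Let $\fc\subset\fg_\ell$ be the inverse image of the centre of $\fg_\ell/\fn_\ell$, and let $\bS$ be the identity component of $\bH_\ell$. In the compact Lie algebra $\fg/\fn$ the normaliser of an abelian subalgebra is its centraliser. Hence $sX-X\in\fn_\ell$ for $s\in\bS$ and $X\in\fc$, and
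\[
c_X(s)=\ell(sX-X)
\]
is linear in $X$ and a homomorphism in $s$. Put
\[
\bL=\{s\in\bS: c_X(s)=0\text{ for all }X\in\fc\}.
\]
This group is connected, because $\bS/\bL$ is a vector group.

\begin{lem}\label{lem:stab}
We have $\fg_\ell+\fp=\fc+\fp$. Every extension $f\in\fg^*$ of $\ell$ satisfies $\bH_f\cap\bS\subset\bL$, and some extension satisfies $\bL\subset\Ad(N)\bH_f$.
\end{lem}

\begin{proof}
The algebra $\fg_\ell/(\fn_\ell\cap\ker\ell)$ is a central extension of the reductive algebra $\fg_\ell/\fn_\ell$. So it is the direct sum of the image of $\fc$ and a unique semisimple ideal. The inverse image $\mf k$ of that ideal is $\bS$-invariant and lies in $\fp$. This gives the first assertion, and the second is clear.

Choose an extension $f$ which vanishes on $\mf k$. For $s\in\bL$ the form $sf-f$ vanishes on $\fn+\fc+\mf k=\fn+\fg_\ell$. With respect to the skew form $f([\cdot,\cdot])$ we have $\fn^\perp=\fg_\ell$, and hence $\fn_\ell^\perp=\fn+\fg_\ell$. So $sf-f=\ad^*(Y)f$ for some $Y\in\fn_\ell$. As $\ad^*(Y)^2f=0$, we obtain $sf=\Ad^*(\exp Y)f$.
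\end{proof}

\section{Representations and Functional Calculus}

An automorphism $h$ acts on measures by transport, written $h(\mu)$, and on representations by $h\rho=\rho\circ h^{-1}$. A measure on a covering group acts in a $G$-module through its image in $G$.

Let $R$ be a connected Lie group of polynomial growth of degree $D$, on which $\bH$ acts smoothly by automorphisms. Let $|x|$ be a word length. Denote by $\cB_0=\cB_0(R)$ the Fr\'echet $*$-algebra of those $b\in L^2(R)$ for which all the norms
\[
\|b\|_{(k)}=\int|b(x)|(1+|x|)^k\,dx
\]
are finite. Let $\cB=\cB(R)$ be the $*$-subalgebra of smooth vectors for the action of $\bH$. It contains $C_c^\infty(R)$. The next lemma is the functional calculus of Dixmier and Hulanicki \cite{Di,Hu84}.

\begin{lem}\label{lem:calc}
\begin{itemize}
\item[(i)] If $b=b^*\in\cB_0$, then $\|e^{itb}-1\|_{(k)}=O(|t|^{2k+D+1})$ as $|t|\to\infty$. If $b=b^*\in\cB$, then $e^{itb}-1$ grows polynomially in $\cB$. Hence $\psi(b)\in\cB$ for $\psi\in C_c^\infty(\RR)$ with $\psi(0)=0$.
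\item[(ii)] If $\Sigma$ is closed in the unitary dual of $R$ and $\rho\notin\Sigma$, then some $b\in\cB$ vanishes on $\Sigma$ and has $\rho(b)\ne0$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $t\ge1$ and $|s|\le t$, and let $b'$ be the restriction of $b$ to $\{|x|\le t\}$. In the series for $e^{isb'}$, the terms of order at least $10t(1+\|b\|_1)$ have a bounded sum of norms $\|\cdot\|_{(k)}$. The other terms are supported in a ball of radius $Ct^2$. On this ball we use $\|e^{isb'}-1\|_2\le t\|b\|_2$ and the Cauchy--Schwarz inequality. The result is
\[
\|e^{isb'}\|_{(k)}\le M:=Ct^{2k+D+1}.
\]
For large $t$ we have $tM\|b-b'\|_{(k)}\le1/2$, so Duhamel's formula gives $\|e^{isb}\|_{(k)}\le2M$. Derivatives along $\bH$ are estimated inductively from
\[
X(e^{itb})=i\int_0^te^{isb}X(b)e^{i(t-s)b}\,ds .
\]

(ii) Take a self-adjoint element of $C^*(R)$ which vanishes on $\Sigma$ and has norm one at $\rho$. Approximate it within $1/4$ by a self-adjoint element of $\cB$. Apply a function $\psi$ which is $0$ for $|t|\le1/4$ and $1$ for $3/4\le|t|\le5/4$.
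\end{proof}

\begin{lem}\label{lem:corner}
Let $\rho$ be an irreducible representation of $R$ such that $\rho(C^*(R))$ contains the compact operators. Regard $\bH\rho=\bH/\bH_\rho$ as a manifold. There are an open neighbourhood $U$ of $\rho$ in it and $p=p^*\in\cB$ with the following properties. For $\omega\in U$ the operator $\omega(p)$ is a projection of rank one. For each $\psi\in C_c^\infty(U)$ there is $b\in\cB$ with
\[
\omega(b)=\psi(\omega)\,\omega(p)\qquad(\omega\in U).
\]
If $\psi$ is real we may take $b=b^*$, and if $0\le\psi\le1$ we may also take $\|b\|_*\le2$.
\end{lem}

\begin{proof}
The group $\bH_\rho$ is closed, since $\rho$ is determined by its kernel in $C^*(R)$. Choose $b=b^*\in\cB$ with $\rho(b)$ close to a projection of rank one. The same then holds for nearby $\omega$, and functional calculus yields $p$ and $U$.

The functions $x_b(\omega)=\tr\omega(pbp)$, for $b=b^*\in\cB$, are smooth on $U$. They separate points, because inequivalent irreducible representations have different vector states. Take a point where the span of their differentials has maximal dimension, and choose $x_{b_1},\dots,x_{b_d}$ whose differentials form a basis of this span. Near that point every $x_b$ is constant on the level manifolds of $(x_{b_1},\dots,x_{b_d})$. So these functions are local coordinates. After a translation by an element of $\bH$ and a shrinking of $U$, they are coordinates on a neighbourhood $U$ of $\rho$.

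Express $\psi$ in these coordinates as $\psi(x)=\int\widehat\psi(t)e^{it\cdot x}\,dt$, and put
\[
b=\int_{\RR^d}\widehat\psi(t)\,p\,e^{it_1pb_1p}\cdots e^{it_dpb_dp}\,dt .
\]
The integral converges in $\cB$ by Lemma \ref{lem:calc}. For the last assertions take the self-adjoint part, and apply a function bounded by $2$ which is the identity on $[0,1]$.
\end{proof}

Let $\sigma$ be the Kirillov representation of $\wt N$ attached to $\ell\in\fn^*$. The Lie algebra of its kernel is the largest ideal of $\fn$ in $\ker\ell$. The Kirillov map from $\fn^*/N$ to the dual of $\wt N$ is a homeomorphism \cite{Br}. We also need Duflo's theorem \cite{Du72,Du82}: a two-fold covering of the group of automorphisms of $\fn$ fixing $\ell$ has a unitary representation $W$ on the space of $\sigma$ such that
\begin{equation}\label{eq:duflo}
\begin{aligned}
W(s)\sigma(n)W(s)^{-1}&=\sigma(s(n)),\\
dW(\ad Y)&=d\sigma(Y)-i\ell(Y)\qquad(Y\in\fn_\ell).
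\end{aligned}
\end{equation}

Since $\wt P/\wt N$ is compact, $L^1(\wt P)$ acts by compact operators in $\Ind_{\wt N}^{\wt P}\sigma$. So this representation is a countable sum of irreducible ones with finite multiplicities. We say that these \emph{lie over} $\ell$. By Mackey's theory \cite{Ma} every irreducible representation of $\wt P$ lies over some $\ell$, and its restriction to $\wt N$ has the orbit $P\sigma$ as support.

For $X\in\fc$ let $P_X=\RR\ltimes\wt P$ have the Lie algebra $\RR\partial\oplus\fp$, with $[\partial,Y]=[X,Y]$. The action of $\bH$ extends to $P_X$ by $h\partial=\partial+(hX-X)$. The homomorphism $P_X\to G$ with $\partial\mapsto X$ is $\Ad(G)$-equivariant. Let $\chi_\theta$ be the character of $P_X/\wt P$ with $\chi_\theta(\exp t\partial)=e^{i\theta t}$.

\begin{lem}\label{lem:rep}
Let $\rho$ lie over $\ell$.
\begin{itemize}
\item[(i)] $\bS\Ad(P)$ is a subgroup of finite index in $\bH_\rho$.
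\item[(ii)] For $X\in\fc$ the representation $\rho$ has an extension $x$ to $P_X$. Its extensions are the pairwise inequivalent representations $x\otimes\chi_\theta$, and $x\circ s\cong x\otimes\chi_{c_X(s)}$ for $s\in\bS$.
\item[(iii)] If $U$ is a neighbourhood of $\rho$ in the manifold $\bH\rho$, then $\rho$ is not in the closure of $\bH\rho\setminus U$ in the dual of $\wt P$.
\end{itemize}
\end{lem}

\begin{proof}
(i) The connected group $\bS$ permutes the countably many representations over $\ell$, with closed stabilisers. So it fixes each of them. Conversely $\bH_\rho$ preserves $P\sigma$, so $\bH_\rho\subset\bH_\ell\Ad(P)$.

(ii) The first assertions hold because $\exp(t\ad X)\in\bS$ fixes $\rho$ and $\RR$ has no non-trivial multipliers. Extend $\sigma$ to $\RR\ltimes\wt N$ by $\sigma'(\exp t\partial)=W(\exp t\ad X)$. By \eqref{eq:duflo},
\begin{align*}
d\sigma'(s\partial)&=dW(\ad X)+d\sigma(sX-X)=dW(\ad sX)+ic_X(s)\\
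&=W(s)\,d\sigma'(\partial)\,W(s)^{-1}+ic_X(s).
\end{align*}
Hence the representation $\Pi$ of $P_X$ induced from $\sigma'$ satisfies $\Pi\circ s\cong\Pi\otimes\chi_{c_X(s)}$. Its restriction to $\wt P$ is $\Ind\sigma$. So the set of $\theta$ for which $x\otimes\chi_\theta$ occurs in $\Pi$ is finite and non-empty. If $x\circ s\cong x\otimes\chi_c$, this set is invariant under translation by $c-c_X(s)$. Thus $c=c_X(s)$.

(iii) Let $h_n\rho\to\rho$ in the dual. Restrict to $\wt N$ and use the Kirillov homeomorphism. After passing to a subsequence and changing $h_n$ by elements of $\Ad(P)$, we have $h_n\ell\to\ell$. By Lemma \ref{lem:hull}(iv), $h_n=u_ns_n$ with $u_n\to1$ and $s_n\in\bH_\ell$. Then $s_n\rho\to\rho$. But $\bH_\ell\rho$ is a finite set of closed points. So $h_n\rho=u_n\rho\in U$ for large $n$.
\end{proof}

Call $\ell$ \emph{faithful} if $\ker\ell$ contains no non-zero $\bA$-invariant subspace. The following lemma is related to the decay of matrix coefficients studied in \cite{HM}.

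\begin{lem}\label{lem:decay}
Let $\ell$ be faithful, and suppose that some exponent does not vanish at $h\in\bH_\ell$. Then there are an exponent $\lambda$ with $\lambda(h)\neq0$ and a bounded measure $q$ on $\wt N$ with $\sigma(q)\ne0$ such that
\begin{equation}\label{eq:decay}
\|\Pi(q^*\,a(q))\|\le Ce^{-\lambda(a)/2}\qquad(a\in\bA)
\end{equation}
for all unitary representations $\Pi$ of $\wt N$. If $h$ fixes an extension $f$ of $\ell$, then $h$ has an eigenvalue of modulus $e^{\lambda(h)}$ on $\fg/\fg_f$.
\end{lem}

\begin{proof}
Let $\fg=\bigoplus\fg^\mu$ be the grading in which the eigenvalues of $h$ on $\fg^\mu$ have modulus $e^\mu$. For $\mu\ne0$ we have $\fg^\mu\subset\ker\ell\subset\fn$. The subalgebra $\mf e$ generated by these $\fg^\mu$ is a non-zero ideal. By Lemma \ref{lem:hull}(i), $\mf a$ is spanned by inner derivations and derivations which preserve the grading. Hence the ideals constructed below from the grading are $\bA$-invariant.

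Let $\fz\subset\fz'$ be the centre and the second centre of $\mf e$. For $\mu\ne0$ the space $\fz\cap\fg^\mu$ is an invariant ideal in $\ker\ell$, so it is zero. Thus $\fz\subset\fg^0$. In particular $\mf e$ is not abelian, and $\fz'\neq\fz$. Moreover $[\fz'\cap\fg^0,\fg^\mu]\subset\fz\cap\fg^\mu=0$ for $\mu\ne0$, so $\fz'\cap\fg^0=\fz$. Hence $\fz'\cap\fg^\mu\ne0$ for some $\mu\ne0$.

The invariant ideal $\fz+(\fz'\cap\fg^\mu)$ is abelian, as $\fz\cap\fg^{2\mu}=0$. In it choose an invariant $\mf v\supset\fz$ with $\mf v/\fz$ irreducible, and let $\lambda$ be the exponent of $\mf v/\fz$. Then $\lambda(h)=\mu$. The form $\ell$ does not vanish on the non-zero invariant space $[\mf v,\mf e]$. So there are $X\in\mf v\cap\fg^\mu$ and $Y\in\mf e$ such that $Z=[Y,X]$ has $\ell(Z)\ne0$. In particular $X\notin\fg_f$, which proves the last assertion.

Since $d\sigma(Z)\ne0$, there is $q_1\in L^1(\exp\mf v)$ with $\sigma(q_1)\neq0$ whose Fourier transform has compact support $\Omega\subset\{\xi\in\mf v^*:\xi(Z)\ne0\}$. Choose $q_2\in C_c(\exp\RR Y)$ such that $q=q_1q_2$ has $\sigma(q)\ne0$. Let $\Theta$ be the spectral projection of $\Pi|_{\exp\mf v}$ for the set $\Omega\cap a\Omega$. Then
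\[
\|\Pi(q^*a(q))\|^2\le C\|\Pi(q_2^*)\Theta\|^2=C\|\Theta\,\Pi(q_2q_2^*)\,\Theta\|.
\]
The element $\exp tY$ moves $\xi\in\Omega$ by $-t\,\xi([Y,\cdot])$. This vector lies in $(\mf v/\fz)^*$ and has length at least $c|t|$, with $c>0$. Two points of $a\Omega$ whose difference lies in $(\mf v/\fz)^*$ are at distance at most $Ce^{-\lambda(a)}$. Hence $\Theta\Pi(\exp tY)\Theta=0$ for $|t|>C'e^{-\lambda(a)}$. Since $q_2q_2^*$ is a bounded function of $t$, \eqref{eq:decay} follows.
\end{proof}

\section{Spectral Radii in Vector Valued $L^1$-Algebras}

Let $\cA$ be a $C^*$-algebra, faithfully represented on a Hilbert space. A \emph{weight} is a continuous submultiplicative function $v\ge1$ with $v(x^{-1})=v(x)$. Let $L_G$ be the left regular representation. For a closed normal subgroup $M$, a weight $v$ on $G/M$ and $F\in L^1(G,\cA)$ put
\[
F_M(xM)=\int_ML_G(xm)\otimes F(xm)\,dm,\qquad
\|F\|_{M,v}=\int_{G/M}\|F_M\|\,v ,
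\]
with Haar measures normalised by Weil's formula. The function $F_M$ is the density of the image on $G/M$ of the operator valued measure $L_G(x)\otimes F(x)\,dx$. Hence $\|\cdot\|_{M,v}$ is submultiplicative, and convolution by a measure $\mu$ on either side multiplies it by at most $\int v\,d|\mu|$. Let $r_{M,v}$ be the associated spectral radius. We have
\[
\|F\|_{M,v}\le\|F\|_{\{e\},v}=\|vF\|_1,\qquad \|F\|_{G,1}\le\|F\|_* .
\]

The next lemma is a relative form of Hulanicki's argument \cite{Hu72}. The ascent through a normal series which follows it is modelled on \cite{Lu79,Om}.

\begin{lem}\label{lem:step}
Let $M\subset M'$ be closed normal subgroups, with $B=M'/M$ unimodular, and let $v,w$ be weights on $G/M'$. Suppose that $B$ has a continuous subadditive length function whose balls of radius $t$ have measure at most $C(1+t)^d$. Suppose that conjugation by $x\in G$ multiplies lengths by at most $w(x)$ and Haar measure by at most $w(x)^d$. Put $v'=vw^{2d}$. Then $r_{M,v}(F)\le r_{M',v'}(F)$ whenever $\|v'F\|_1<\infty$.
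\end{lem}

\begin{proof}
Write $F=F'+F''$ with $F'\in C_c(G,\cA)$ and $\|v'F''\|_1<\varepsilon$. Expand $(F_M)^n$ into words in $F'_M$ and $F''_M$. The words with at most one factor $F'_M$ contribute $O(n\varepsilon^{n-1})$ to $\|F^n\|_{M,v}$.

Consider a word with $k\ge2$ such factors. Write each $F''_M$ as an integral of point masses, and each $F'_M$ as an integral of its restrictions to the cosets of $B$. The word becomes an integral of products $\delta_{x_1}\nu_1\cdots\delta_{x_n}\nu_n$, where the $\nu_j$ are operator valued measures on $B$ of two kinds. For the first kind, $\nu_j=F''_M(x_j)\delta_e$. For the second kind, $x_j$ lies in the support of $F'_M$ and $\nu_j$ has the density $b\mapsto F'_M(x_jb)$. These densities are uniformly bounded and supported in a fixed ball.

Put $L_B(\nu)=\int L_B(b)\otimes d\nu(b)$. By Fell's absorption principle for $M'$, the measures of the second kind satisfy $\|L_B(\nu_j)\|=\|F'_{M'}(x_jB)\|$.

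Move all $\delta_{x_j}$ to the left. This transforms each $\nu_j$ by a conjugation, which does not change $\|L_B(\nu_j)\|$. Put $W=\prod_jw(x_j)$. The product of the transformed measures is supported in a ball of radius $CnW$, and the transformed densities have $L^2$-norm at most $CW^{d/2}$. For operator valued functions $k_1,k_2$ and a measure $\nu$ on $B$, the Cauchy--Schwarz inequality gives
\[
\sup_b\|(k_1\nu k_2)(b)\|\le\|k_1\|_2\,\|L_B(\nu)\|\,\|k_2\|_2 .
\]
Apply this with the first and the last measure of the second kind as $k_1$ and $k_2$. The total variation of the product is then at most $Cn^dW^{2d}\prod'\|L_B(\nu_j)\|$, where $\prod'$ omits these two factors.

Integrate over the $x_j$, the two omitted variables running through a compact set. The word has norm at most $Cn^d\alpha^{k-2}\varepsilon^{n-k}$, where $\alpha=\|F'\|_{M',v'}$. The sum over all these words is at most $Cn^{d+2}(\alpha+\varepsilon)^{n-2}$. Thus $r_{M,v}(F)\le\|F\|_{M',v'}+2\varepsilon$. Let $\varepsilon\to0$ and apply the result to the powers of $F$.
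\end{proof}

From now on $w=\exp\sum_\lambda|\lambda|$, the sum being taken over the exponents.

\begin{prop}\label{prop:radius}
There is $c_0\geq0$ such that $r(F)\le\|F\|_{N,w^{c_0}}$ whenever $\|w^{c_0}F\|_1<\infty$. Moreover $r_{N,1}(F)\le\|F\|_*$ for all $F\in L^1(G,\cA)$.
\end{prop}

\begin{proof}
There is a finite chain of closed normal subgroups of $G$ from $\{e\}$ to $N$ whose first factor is a torus and whose other factors are vector groups with irreducible action. Lemma \ref{lem:step} applies to a compact factor with the length function $0$, and to the other factors by Lemma \ref{lem:hull}(ii). This proves the first assertion.

The group $G_0/N$ is an extension of a compact group by a vector group on which $G$ acts trivially. So the lemma, with trivial weights, gives $r_{N,1}\le r_{G_0,1}$. Consider the open normal subgroups $M$ with $r_{N,1}\le r_{M,1}$. If $M$ is the union of a chain $(M_i)$ of them, then $\|F\|_{M,1}=\inf_i\|F\|_{M_i,1}$, as one sees by approximating $F$ by functions of compact support. Hence $\|F^n\|_{M,1}\ge r_{N,1}(F)^n$ for all $n$. By Zorn's lemma there is a maximal such $M$.

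If $M\ne G$, take a non-trivial finite conjugacy class in $G/M$. It generates a virtually abelian normal subgroup, and the associated word length is $G$-invariant. Lemma \ref{lem:step} then contradicts maximality. So $M=G$.
\end{proof}

\section{Symmetry of the Vector Valued $L^1$-Algebra}

For the moment let $G$ be any locally compact group, and put $\cL=L^1(G,\cA)$. A simple $\cL$-module $E$ is a Banach space, being the quotient of $\cL$ by a maximal modular left ideal. Bounded measures on $G$ and elements of $\cA$ are commuting multipliers of $\cL$, so they act on $E$. We write $E(\mu)$ for the operator of $\mu$. The action of $G$ is isometric and strongly continuous. Irreducibility implies
\begin{equation}\label{eq:prime}
E(\mu)\ne0,\ E(\nu)\ne0\ \Longrightarrow\ E(\mu\delta_g\nu)\ne0\text{ for some }g\in G .
\end{equation}
For an irreducible representation $\kappa$ of a compact normal subgroup $K$, let $e_\kappa\in L^1(K)$ be its central idempotent and $G_\kappa$ its stabiliser, which is open. By the Peter--Weyl theorem $E(e_\kappa)\ne0$ for some $\kappa$.

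\begin{lem}\label{lem:crit}
Each of the following conditions implies that $E$ is preunitary.
\begin{itemize}
\item[(i)] There are bounded measures $q,q'$ with $E(q'q)\ne0$ such that $r(E(a))\le\|a\|_*$ for all $a\in q\cL q'$.
\item[(ii)] $E(e_\kappa)\neq0$ and $e_\kappa L^1(G_\kappa,\cA)$ is symmetric.
\end{itemize}
\end{lem}

\begin{proof}
(i) Choose $\xi=q\eta$ with $q'\xi\ne0$, and $F\in\cL$ with $Fq'\xi=\eta$. Then $u=qFq'$ fixes $\xi$. If $m\in\cL$ annihilates $\xi$, then $u(u-m)u\in q\cL q'$ fixes $\xi$, so $1\le\|u\|_*^2\|u-m\|_*$. Hence the annihilator of $\xi$ is not dense in the enveloping $C^*$-algebra, and it lies in the left kernel of a state. The associated cyclic representation receives a bounded non-zero intertwining map from $E$. This map is injective because $E$ is simple.

(ii) We have $e_\kappa\cL e_\kappa=e_\kappa L^1(G_\kappa,\cA)$, a direct summand of $L^1(G_\kappa,\cA)$. By induction from the open subgroup $G_\kappa$, each of its $*$-representations is contained in the restriction of a $*$-representation of $\cL$. So (F1) gives (i) with $q=q'=e_\kappa$.
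\end{proof}

We return to a reduced pair. The use of the Nagata--Higman theorem in the next proof follows Ludwig \cite{Lu83}.

\begin{lem}\label{lem:kernel}
For every simple $\cL$-module $E$ there is an irreducible unitary representation $\rho$ of $\wt P$ such that, for $b\in\cB_0(\wt P)$,
\[
E(b)=0\iff (g\rho)(b)=0\text{ for all }g\in G .
\]
\end{lem}

\begin{proof}
Let $\mathcal I$ be the kernel of $E$ in $L^1(\wt P)$. Let $\Sigma$ be the closed $G$-invariant set of irreducible unitary representations which annihilate $\mathcal I$. Let $\mathcal J$ be the $*$-algebra of those $b\in\cB_0$ which vanish on $\Sigma$. We show that $E(\mathcal J)=0$.

Each $b\in\mathcal J$ lies in the $C^*$-closure of $\mathcal I$. Since $\wt P$ is symmetric by (F3),
\[
r(E(b))\le\inf_{b'\in\mathcal I}r(b-b')\le\inf_{b'\in\mathcal I}\|b-b'\|_*=0 .
\]
For $b=b^*$ the entire function $e^{itE(b)}$ therefore has exponential type zero, and it is $O(|t|^{D+1})$ on the real line. So it is a polynomial, and $E(b)^{D+2}=0$. For self-adjoint $b_1,b_2\in\mathcal J$ the identity $E(b_1+zb_2)^{D+2}=0$ extends from real to complex $z$. Thus $E(\mathcal J)$ is a nil algebra of bounded index, and it is nilpotent by the Nagata--Higman theorem. As $\mathcal J$ is $G$-invariant, a last non-zero power of $E(\mathcal J)$ would contradict \eqref{eq:prime}. So $E(\mathcal J)=0$. In particular $\Sigma\ne\emptyset$.

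Suppose that $\Sigma$ had disjoint non-empty invariant open subsets $O_1,O_2$. By Lemma \ref{lem:calc}(ii) there are $b_j\in\cB$ which vanish on $\Sigma\setminus O_j$ but not on $\Sigma$. Then $E(b_j)\ne0$, while $b_1\,g(b_2)\in\mathcal J$ for all $g$. This contradicts \eqref{eq:prime}. Since $\Sigma$ is a second countable Baire space, it contains a dense orbit $G\rho$.
\end{proof}

\begin{prop}\label{prop:pos}
Let $(G,N)$ be reduced, with $N$ the nilradical of $G_0$, and let $\tau$ be a $G$-invariant tame character of $T$. Then $e_\tau L^1(G,\cA)$ is symmetric.
\end{prop}

\begin{proof}
Let $E$ be a simple $\cL$-module on which $T$ acts by $\tau$. By (F1) it suffices to show that $E$ is preunitary.

\emph{Step 1: The exponents vanish on $\bL$.}
Let $I$ be the identity component of the kernel of $E$ in $N$. Then $E$ is a module over $L^1(G/I,\cA)$, and we replace $(G,N)$ by $(G/I,N/I)$. Take $\rho$ as in Lemma \ref{lem:kernel}, lying over $\ell$. If $\mf i\subset\ker\ell$ is invariant, then $\exp\mf i$ acts trivially in all $g\rho$, and hence on $E$. So $\ell$ is faithful.

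In the same way, $\rho$ is given by $\tau$ on the Lie algebra of $T$. So every extension $f$ of $\ell$, pulled back to the original Lie algebra, is one of the forms in Definition \ref{def:tame}. By tameness and Lemmas \ref{lem:hull}(v) and \ref{lem:decay}, all exponents vanish on $\bH_f$. By Lemma \ref{lem:stab} they vanish on $\bL$.

\emph{Step 2: Implementing an exponent.}
Fix an exponent $\lambda$. By Step 1 there is $X\in\fc$ with $\lambda=-c_X$ on $\bS$. Let $\mathcal X$ be the set of equivalence classes of extensions to $P_X$ of the representations in $\bH\rho$. The group $\bH_\rho$ acts on the extensions of $\rho$ by $hx=x\otimes\chi_{c(h)}$, for a homomorphism $c$. By Lemma \ref{lem:rep}, $c=\lambda$ on the subgroup $\bS\Ad(P)$ of finite index, and hence on $\bH_\rho$. Therefore there is a function $\Lambda:\mathcal X\to\RR$ with
\begin{equation}\label{eq:Lambda}
\Lambda(hx\otimes\chi_\theta)=\Lambda(x)+\lambda(h)+\theta\qquad(h\in\bH,\ \theta\in\RR).
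\end{equation}

Take $U$ and $p\in\cB=\cB(\wt P)$ from Lemma \ref{lem:corner}. For an extension $x$ of $\omega\in U$ define the real number $\zeta(x)$ by
\[
x(p)\,dx(\partial)\,x(p)=i\zeta(x)\,x(p).
\]
This makes sense, and $\zeta(hx)$ is smooth in $h$. Indeed, for a smooth vector $\xi$ and $y\in P_X$, the vector
\[
x(y)\,x(h^{-1}(p))\xi=x\bigl((\Ad y)h^{-1}(p)\bigr)\,x(y)\xi
\]
is smooth in $(y,h)$. Since $\zeta(x\otimes\chi_\theta)=\zeta(x)+\theta$, the difference $\Lambda-\zeta$ is a smooth function on $U$. After shrinking $U$ we find $b_0=b_0^*\in\cB$ with $\omega(b_0)=(\Lambda-\zeta)(\omega)\,\omega(p)$ on $U$. We use the same $U$ for all exponents.

Let $p'\in\cB$ be the derivative of $\exp(t\ad X)(p)$ at $t=0$, and put
\[
b=pp'-p'p+ib_0=-b^* .
\]
We have $x(p')=[dx(\partial),x(p)]$. Over $U$, where $x(p)$ is a projection, this gives $x(p')=x(pp'+p'p)$ and $x(pp'p)=0$. It follows that $dx(\partial)+x(b)$ commutes with $x(p)$ and equals $i\Lambda(x)$ on its range.

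The Dyson series for the generator $\partial+b$ defines a one-parameter group of measures $v_t=(1+b_t)\delta_{\exp t\partial}$ on $P_X$, with $b_t\in\cB_0$. For $x$ over $U$,
\begin{equation}\label{eq:vt}
x(v_t)x(p)=x(p)x(v_t)=e^{it\Lambda(x)}x(p).
\end{equation}
As $w=1$ on $P$, the images of these measures in $G$ satisfy $\int w^c\,d|v_t|\le e^{C_c|t|}$ for every $c\ge0$.

By Lemmas \ref{lem:rep}(iii) and \ref{lem:calc}(ii) there is $d\in\cB$ which vanishes on $\bH\rho\setminus U$ but not at $\rho$. After multiplying $d$ on the right by an element of $\cB$ we have $\rho(dp)\ne0$. Put $\varphi=(dp)^*dp$. By Lemma \ref{lem:kernel}, $E(\varphi^n)\ne0$ for all $n$. We claim that
\begin{equation}\label{eq:inner}
E(v_t\varphi\delta_g\varphi v_{-t})=e^{it\lambda(g)}E(\varphi\delta_g\varphi)\qquad(g\in G,\ t\in\RR).
\end{equation}
The difference of the two sides is $E(k\delta_g)$, where
\[
k=v_t\varphi\; g(\varphi v_{-t})-e^{it\lambda(g)}\varphi\; g(\varphi)\in\cB_0(\wt P).
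\]
Let $x$ extend $\omega\in\bH\rho$. If $\omega$ or $g^{-1}\omega$ is outside $U$, both terms vanish in $x$. Otherwise $x(k)=0$ by \eqref{eq:vt}, because $\Lambda(x)-\Lambda(g^{-1}x)=\lambda(g)$. So $E(k)=0$ by Lemma \ref{lem:kernel}.

\emph{Step 3: Removing the weight.}
Let $\gamma_\varepsilon$ be the centred Gaussian density of variance $\varepsilon$, and put $\mu_\lambda=\int\gamma_\varepsilon(t)v_t\,dt$. We have
\[
\int\gamma_\varepsilon(t-t')\gamma_\varepsilon(t')e^{-ist'}dt'=\gamma_{2\varepsilon}(t)\,e^{-\varepsilon s^2/4-ist/2}.
\]
Together with \eqref{eq:inner} this gives $E(\mu_\lambda\varphi F\varphi\mu_\lambda)=E(\Phi_\lambda F)$ for $F\in\cL$, where
\[
\Phi_\lambda F=\int\gamma_{2\varepsilon}(t)\,v_t\varphi F_t\varphi\,dt,\qquad
F_t(g)=e^{-\varepsilon\lambda(g)^2/4-it\lambda(g)/2}F(g).
\]
The scalar factor in $F_t$ is constant on the cosets of $N$ and decays faster than every exponential in $|\lambda(g)|$. Hence
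\[
\|\Phi_\lambda F\|_{M,\,ve^{c|\lambda|}}\le C\|F\|_{M,v}\qquad(M=\{e\}\text{ or }M=N)
\]
for every $c\geq0$ and every weight $v$ on $G/N$ bounded by a power of $w$. The constant does not depend on $F$.

Let $\lambda_1,\dots,\lambda_m$ be the exponents. Put
\[
q=\mu_{\lambda_m}\varphi\cdots\mu_{\lambda_1}\varphi,\qquad
q'=\varphi\mu_{\lambda_1}\cdots\varphi\mu_{\lambda_m},\qquad
\Phi=\Phi_{\lambda_m}\circ\dots\circ\Phi_{\lambda_1}.
\]
As $\varepsilon\to0$, $E(q'q)$ tends strongly to $E(\varphi^{2m})$. Fix $\varepsilon$ with $E(q'q)\ne0$. By Proposition \ref{prop:radius},
\[
r(E(qFq'))\le r(\Phi F)\le\|\Phi F\|_{N,w^{c_0}}\le C\|F\|_{N,1}.
\]
For $a=qFq'$ apply this to $a^n=q(Fq'a^{n-2}qF)q'$ and take $n$-th roots. We obtain $r(E(a))\le r_{N,1}(a)\le\|a\|_*$. By Lemma \ref{lem:crit}(i), $E$ is preunitary.
\end{proof}

\section{Non-Symmetry}

An element of $\bL$ need not come from $G$. The next lemma provides a substitute: a rule, given by finitely many pieces, for moving far along $\bL$ by elements of $G$ while staying at bounded distance from $\bL$.

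Let $(G,N)$ be reduced, let $\ell\in\fn^*$, and let $\mf l$ be the Lie algebra of $\bL$. Let $Z_0$ and $L$ be the connected subgroups of $\wt\bH$ with Lie algebras $\ad\fg$ and $\mf l$. By Lemma \ref{lem:hull}(i), $\wt\bH/Z_0$ is a simply connected nilpotent group. We denote elements of $\wt\bH$ and their images in $\bH$ by the same letter.

\begin{lem}\label{lem:return}
Let $\lambda$ be an exponent which does not vanish on $\bL$. There are $r\ge0$, $\alpha>0$ and a smooth map $u:\RR^r\to\wt\bH$, with $u(0)=1$, which induces an embedding of $\RR^r$ in $\wt\bH/Z_0L$. For each integer $k\geq1$ there is a finite set $\Gamma_k$ of diffeomorphisms of $\RR^r$ with the following properties.
\begin{itemize}
\item[(i)] For $\gamma\in\Gamma_k$ there are continuous maps $g_\gamma:\RR^r\to G$ and $s_\gamma:\RR^r\to\bL$ with
\[
\Ad(g_\gamma(y))\,u(y)=u(\gamma y)\,s_\gamma(y),\qquad\lambda(s_\gamma(y))=k\alpha .
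\]
\item[(ii)] The cardinality of $\Gamma_k$, and the Lipschitz constants on $[-2,2]^r$ of its elements and their inverses, are bounded by a polynomial in $k$.
\item[(iii)] Let $\theta\in[0,1)^r$ and $F_\theta=[0,1)^r-\theta$. For $y\in F_\theta$ exactly one $\gamma\in\Gamma_k$ has $\gamma y\in F_\theta$. Let $y_0=0,y_1,y_2,\dots$ be the resulting orbit. If $\theta$ is uniformly distributed in $[0,1)^r$, then so is $y_n+\theta$ for each $n$.
\end{itemize}
If $d\lambda$ does not vanish on $\mf l\cap\ad\fg$, one can take $r=0$.
\end{lem}

\begin{proof}
If $\ad X\in\mf l$ and $\alpha=d\lambda(\ad X)>0$, take $r=0$, $g_\gamma=\exp kX$ and $s_\gamma=\Ad g_\gamma$. So suppose that $d\lambda$ vanishes on $\mf l\cap\ad\fg$.

Let $\Gamma\subset\wt\bH$ be the inverse image of $\Ad(G)$. By Lemma \ref{lem:hull}(iii) it spans the abelianisation of $\wt\bH/Z_0$. So its iterated commutators span the successive quotients of the lower central series. Refining this series, we get connected normal subgroups $Z_0\subset Z_1\subset\dots\subset Z_m=\wt\bH$ and elements $\gamma_j\in\Gamma\cap(Z_j\setminus Z_{j-1})$ such that $Z_j/Z_{j-1}\cong\RR$ is central in $\wt\bH/Z_{j-1}$. Let $\fz_j$ be the Lie algebra of $Z_j$.

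Let $i\geq1$ be the least index for which $d\lambda$ does not vanish on $\mf l\cap\fz_i$. Let $L_i$ be the connected subgroup with this Lie algebra. Replacing $\gamma_i$ by its inverse if necessary, we find $S\in\mf l\cap\fz_i$ with $\gamma_i\in\exp(S)Z_{i-1}$ and $\alpha=d\lambda(S)>0$. The group $L_i\cap Z_{i-1}$ is connected, being the kernel of a homomorphism of $L_i$ onto $\RR$. So $\lambda$ vanishes on it.

In a simply connected nilpotent group, connected subgroups are closed and have connected intersections. Hence $Y=Z_i/Z_0L_i$ is a closed submanifold of $\wt\bH/Z_0L$, and $Z_{i-1}$ is transitive on it. Each map $Z_{j-1}\backslash Y\to Z_j\backslash Y$ is either bijective or a principal bundle for $Z_j/Z_{j-1}$. Let $j_1<\dots<j_r<i$ be the indices of the second kind. Choose $X_\nu\in\fz_{j_\nu}$ with $\exp X_\nu\in\gamma_{j_\nu}Z_{j_\nu-1}$, and put
\[
u(y)=\exp(y^1X_1)\cdots\exp(y^rX_r).
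\]
This gives polynomial coordinates $\RR^r\cong Y$.

Since the groups $Z_j/Z_{j-1}$ are central, an element of $Z_i$ acts by adding to each $y^\nu$ a polynomial in $y^{\nu+1},\dots,y^r$. The element $\gamma_{j_\nu}$ adds $1$ to $y^\nu$ and fixes $y^{\nu+1},\dots,y^r$. So for $y\in F_\theta$ there are unique integers $k_r,\dots,k_1$, determined in this order, such that
\[
\gamma=\gamma_{j_1}^{k_1}\cdots\gamma_{j_r}^{k_r}\gamma_i^k
\]
maps $y$ into $F_\theta$. Let $\Gamma_k$ consist of the maps which arise for some $\theta$ and $y$. The points $\gamma^{\pm1}y$ are polynomial in $k,k_1,\dots,k_r,y$. So the $k_\nu$ which occur are polynomially bounded in $k$, and (ii) follows.

By downward induction on $\nu$, the class of $y_n^\nu$ modulo $1$ depends only on $\theta^{\nu+1},\dots,\theta^r$. Conditionally on these, $y_n^\nu+\theta^\nu$ is uniform in $[0,1)$. This proves (iii).

Finally, $\gamma u(y)=z(y)u(\gamma y)s(y)$ with $z(y)\in Z_0$ and $s(y)\in L_i$. The map $\wt G_0\times L_i\to Z_0L_i$ is a fibre bundle and $\RR^r$ is contractible. So we can choose $s(y)$ and a lift of $z(y)$ to $\wt G_0$ continuously. Then $z(y)^{-1}\gamma$ lifts to a continuous map $g_\gamma$ into $G$. Computing modulo $Z_{i-1}$ gives $s(y)\in\exp(kS)(L_i\cap Z_{i-1})$, so $\lambda(s(y))=k\alpha$.
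\end{proof}

\begin{prop}\label{prop:neg}
Let $(G,N)$ be reduced, with $N$ the nilradical of $G_0$, and let $\tau$ be a $G$-invariant character of $T$ which is not tame. Then $e_\tau L^1(G)$ is not symmetric.
\end{prop}

\begin{proof}
We construct matrices over $e_\tau L^1(G)$, depending on $k$, whose $C^*$-norms grow polynomially in $k$ and whose spectral radii grow exponentially. In a suitable representation they act nearly as weighted shifts along the orbit $(y_n)$.

\emph{Step 1: The representation.}
Let $f$ and $h$ violate Definition \ref{def:tame}, and put $\ell=f|_\fn$. Since $\ell$ integrates to $\tau$ on $T$, the representation $\sigma$ factors through $N$. Let $I$ be the identity component of $\bigcap_{g}\ker(g\sigma)$. Its Lie algebra is the largest invariant subspace of $\ker\ell$, and it lies in $\fg_f$. By (F2) and Lemma \ref{lem:hull}(v) we may pass to $(G/I,N/I)$, keeping the notation $e_\tau$ for the image of this measure. Now $\ell$ is faithful. A power of $h$ lies in $\bL$ by Lemma \ref{lem:stab}, so some exponent does not vanish on $\bL$.

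Let $\rho$ be an irreducible subrepresentation of $\Ind_N^P\sigma$, acting on $\cH_\rho$. Let $Q$ be the identity component of its stabiliser in $G$. By Lemmas \ref{lem:rep}(i) and \ref{lem:stab} its Lie algebra is $\fp+\fc$, so $Q$ is normal in $G$. By Mackey's theory there is an irreducible representation $\rho_1$ of $Q$ on a space $\cH_\rho\otimes\cH'$ with $\rho_1|_P=\rho\otimes1$. It is the tensor product of a projective extension of $\rho$ and an irreducible projective representation of the connected abelian group $Q/P$. By the Stone--von Neumann theorem, $\rho_1(C^*(Q))$ contains the compact operators.

For $X\in\fc$ we have $\rho_1(\exp tX)=x(\exp t\partial)\otimes\kappa_X(t)$, where $x$ extends $\rho$ to $P_X$ and $\kappa_X$ is a unitary group. For $s\in\bS$ let $U_s$ be a unitary in $B(\cH_\rho)\otimes1$ which implements $s$ on $\rho\otimes1$. It is unique up to a scalar. Lemma \ref{lem:rep}(ii) gives
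\begin{equation}\label{eq:Us}
\rho_1(\exp tsX)=e^{itc_X(s)}\,U_s\,\rho_1(\exp tX)\,U_s^{-1}.
\end{equation}
For $s=\Ad\exp X'$ with $X'\in\fc$ we have $c_X(s)=\ell([X',X])$, and \eqref{eq:Us} says that $\kappa_{X'}(1)$ and $\kappa_X(t)$ commute up to $e^{itc_X(s)}$. So $\kappa_X$ is scalar for $X$ in
\[
\fc_0=\{X\in\fc:\ell([\fc,X])=0\}.
\]
Note that $\ad\fc_0\subset\mf l$. There are two cases.

(a) Some exponent does not vanish on $\exp\fc_0$. We take $\lambda$ and $q$ from Lemma \ref{lem:decay}, applied to an element of $\Ad\exp\fc_0$. Then $r=0$ in Lemma \ref{lem:return}. Put $R=\wt P$ and $\rho_0=\rho$.

(b) All exponents vanish on $\exp\fc_0$. We take $\lambda$ and $q$ from Lemma \ref{lem:decay}, applied to any element of $\bL$ at which some exponent is non-zero. Let $R\subset\wt G_0$ be the connected subgroup with Lie algebra $\fp+\fc_0$. It has polynomial growth by (F3). The restriction of $\rho_1$ to $R$ is $\rho_0\otimes1$, for an extension $\rho_0$ of $\rho$. If $s\in\bS$ fixes $\rho_0$, then $c_X(s)=0$ for $X\in\fc_0$ by \eqref{eq:Us}. So the form $X\mapsto c_X(s)$ equals $\ell([X',\cdot])$ for some $X'\in\fc$, and $s\in\Ad(Q)\bL$. Hence the Lie algebra of $\bH_{\rho_0}$ lies in $\ad\fg+\mf l$. Therefore
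\begin{equation}\label{eq:proj}
h\rho_0\mapsto hZ_0L\qquad(h\in\wt\bH\text{ near }1)
\end{equation}
is a well defined smooth map near $\rho_0$.

In both cases take $U$ and $p\in\cB=\cB(R)$ from Lemma \ref{lem:corner} for $\rho_0$. In case (b) let $U$ be so small that \eqref{eq:proj} is defined on it. Put
\[
\pi=\Ind_Q^G\rho_1,\qquad\pi_0=\Ind_{\wt Q}^{\wt G_0}\rho_1 .
\]
Then $\pi(e_\tau)=1$. The representation $\pi_0$ acts on sections over the vector group $V=\wt G_0/\wt Q$, on which $\bH$ acts trivially. The group $R$ acts in the fibre over $x$ by $x\rho_0\otimes1$. Periodisation along the covering $V\to G_0/Q$ is a $\wt G_0$-equivariant map $\iota$ from the compactly supported sections into the space of $\pi$.

Let $B_t\subset V$ be the closed ball of radius $t$ for some norm. Let $\cK_t$ be the space of sections supported in $B_t$, and put $\cK=\cK_7$. We scale the norm so that $B_7$ is small enough for the following three properties to hold.
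\begin{itemize}
\item $\iota$ is isometric on $\cK$.
\item $x\mapsto x\rho$ embeds $B_7$ in $\bH\rho$, and $x\mapsto x\rho_0$ embeds $B_7$ in $U$.
\item $(x\rho)(q)\ne0$ for $x\in B_7$.
\end{itemize}
The $x\rho$ with $x\in B_7$ are inequivalent irreducible representations of a group of type I. So $\pi_0(\wt P)$ generates on $\cK$ the von Neumann algebra $\mathcal M$ of all decomposable operators with values in $B(\cH_\rho)\otimes1$.

For $s\in\bL$ put $(\cU_s\eta)(x)=U_s\,\eta(s^{-1}(x))$, where $x\in\wt G_0$. By \eqref{eq:Us} this is a unitary on the space of $\pi_0$, and
\[
\cU_s\pi_0(\mu)\cU_s^{-1}=\pi_0(s(\mu)).
\]
Up to scalars, $\cU_s$ is multiplicative and strongly continuous in $s$. Since $x^{-1}s^{-1}(x)\in\wt P$, its restriction to $\cK$ belongs to $\mathcal M$.

\emph{Step 2: Three approximations.}
Put $\delta=1/15$. Fix a unit vector $\xi\in\cK_1$ with $\pi_0(p)\xi=\xi$, and let $\Xi$ be the projection onto its span.

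First, there is $m\in L^1(\wt G_0)$, with compact support modulo $R$, such that for all $v\in\bH$ near $1$
\begin{equation}\label{eq:m}
\pi_0(v(m))\cK\subset\cK_2,\qquad\|(\pi_0(v(m))-\Xi)|_\cK\|<\delta .
\end{equation}
To see this, recall Green's theorem \cite{Gr} that $C_0(V)\rtimes\wt G_0$ is the tensor product of $C^*(\wt Q)$ and the compact operators on $L^2(V)$. It shows that $\Xi$ is at distance less than $\delta$ from a finite sum $\sum f_j\pi_0(m_j)$, with $f_j\in C_c^\infty(V)$ and $m_j\in C_c(\wt G_0)$. By Lemma \ref{lem:corner} choose $b_j\in\cB$ with $\pi_0(b_j)=f_j\pi_0(p)$ on $\cK$. Choose also $\varphi\in\cB$ belonging to a function $U\to[0,1]$ which is $1$ on the image of $B_1$ and vanishes near the image of $\{2\le|x|\le7\}$. Let $m_j'$ be the part of $m_j$ over $B_4$, and put $m=\sum\varphi b_jm_j'\varphi$. On $\cK$, the operator $\pi_0(m)$ is the above sum multiplied on both sides by the contraction $1_{B_7}\pi_0(\varphi)$, which fixes $\xi$. For $v$ near $1$, $\pi_0(v(\varphi))$ still maps $\cK$ into $\cK_2$. This gives \eqref{eq:m}.

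Second, Kaplansky's density theorem gives, for each $s\in\bL$, an element $z\in L^1(\wt P)$ with $\|z\|_*\le1$ and
\begin{equation}\label{eq:z}
\min_{|c|=1}\|\pi_0(z)\cU_s\xi-c\xi\|<\delta/2 .
\end{equation}
Finitely many $z$ suffice for all $s$ in a compact set.

Third, there is a finite sum
\begin{equation}\label{eq:xi}
\xi_1=\sum_j\pi_0(d_jq)\eta_j,\qquad d_j\in L^1(\wt P),\ \eta_j\in\cK,
\end{equation}
with $\|\xi_1-\xi\|<\delta$. Indeed $\pi_0(q)$ is non-zero in every fibre over $B_7$, so its central support in $\mathcal M$ is $1$.

\emph{Step 3: The matrix.}
Fix $k$, and use the notation of Lemma \ref{lem:return}. From now on, constants $C$ do not depend on $k$ or $n$. Take a grid of half-open cubes in $\RR^r$. Its mesh will be required to be small, depending on $k$ but not on $\theta$ or on the position of the grid. The cubes $\Delta$ which meet $[-1,1]^r$ will index the matrix. Let $y_\Delta$ be the centre of $\Delta$, put $u_\Delta=u(y_\Delta)$, and let $\Delta_n$ be the cube containing $y_n$.

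Fix a smooth $\psi:\RR^r\to[0,1]$, independent of $k$, which is positive exactly on $(0,1)^r$ and has $I_\psi=-\int_{(0,1)^r}\log\psi<\infty$. Let $\psi_\Delta$ be $\psi$ rescaled to $\Delta$, and put $b_\Delta(y)=\psi(y+\theta)\psi_\Delta(y)$. For $r=0$ there is one cube, and we take $\psi=1$.

If $\theta$ and the position of the grid are independent and uniformly distributed, then $-\log b_{\Delta_n}(y_n)$ has expectation $2I_\psi$, by Lemma \ref{lem:return}(iii). By Fatou's lemma we can fix $\theta$ and the position of the grid so that
\begin{equation}\label{eq:fatou}
\limsup_{n\to\infty}\Bigl(\prod_{j=1}^nb_{\Delta_j}(y_j)\Bigr)^{1/n}\ge e^{-2I_\psi}.
\end{equation}

There are $\beta_\Delta\in\cB$ with $\|\beta_\Delta\|_*\le2$ such that
\begin{equation}\label{eq:beta}
\pi_0(v(\beta_\Delta))=b_\Delta(y)\,\pi_0(v(p))\ \text{ on }\cK,\qquad v=u(y)^{-1}u_\Delta,
\end{equation}
for all $y$ within a fixed distance of $y_\Delta$. For $r=0$ this is immediate from Lemma \ref{lem:corner}. Otherwise we are in case (b). Extend $b_\Delta$ to a smooth function $\wt\bH/Z_0L\to[0,1]$. By \eqref{eq:proj}, $h\rho_0\mapsto b_\Delta(u_\Delta hZ_0L)$ is a smooth function on $U$. Cut it off outside a fixed neighbourhood of the image of $B_7$ and apply Lemma \ref{lem:corner}. The fibre of $\pi_0(v(\beta_\Delta))$ over $x$ is $(v^{-1}x\rho_0)(\beta_\Delta)\otimes1$. The value of our function there is $b_\Delta(u(y)Z_0L)=b_\Delta(y)$, which proves \eqref{eq:beta}.

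For every triple $(\Delta',\gamma,\Delta)$ with $\gamma\in\Gamma_k$ and $\gamma\Delta\cap\Delta'\ne\emptyset$ put
\[
a_{\Delta',\gamma,\Delta}=e_\tau\;u_{\Delta'}(\beta_{\Delta'}mz)\;\delta_{g_\gamma(y_\Delta)}\;u_\Delta(m)\in e_\tau L^1(G).
\]
Here $z$ satisfies \eqref{eq:z} for $s=s_\gamma(y_\Delta)$. It is taken from a finite set chosen before the mesh. Let $a$ be the matrix with entries $a_{\Delta',\Delta}=\sum_\gamma a_{\Delta',\gamma,\Delta}$.

Each term has $C^*$-norm at most $2\|m\|_1^2$. By Lemma \ref{lem:return}(ii), the number of terms in any row or column is bounded by a polynomial in $k$, whatever the mesh. Schur's test gives
\begin{equation}\label{eq:upper}
\|a\|_*\le Ck^C .
\end{equation}
As $\lambda$ vanishes on $R$, Lemma \ref{lem:return}(i) shows that the entries of $a^n$ are supported in
\begin{equation}\label{eq:supp}
\{g\in G:\lambda(g)\ge n(k\alpha-C)\}.
\end{equation}

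\emph{Step 4: The powers of the matrix.}
By a \emph{frame at $y$} we mean an operator $J=c\,\pi(g)\,\iota\,\cU_s^{-1}$, where $|c|=1$, $g\in G$, $s\in\bL$ and $\Ad g=u(y)s$. For example, $J_0=\iota$ is a frame at $0$. A frame is isometric on $\cK$. For measures $\mu$ on $\wt G_0$ with bounded support in $V$ it satisfies
\begin{equation}\label{eq:frame}
\pi\bigl(u(y)(\mu)\bigr)J=J\pi_0(\mu).
\end{equation}
By Lemma \ref{lem:return}(i), $\pi(g_\gamma(y))J=J'\cU_{s_\gamma(y)}$ for a frame $J'$ at $\gamma y$.

Let $J$ be a frame at $y\in\Delta$. From these relations and \eqref{eq:beta} we get, on $\cK$,
\[
\pi(a_{\Delta',\gamma,\Delta})J=b_{\Delta'}(\gamma y)\,J'A,
\]
where
\[
A=\pi_0(v'(pm))\;\bigl[\pi_0(v'(z))\,\pi_0(x)\,\cU_{s_\gamma(y)}\bigr]\;\pi_0(v(m)).
\]
Here $v=u(y)^{-1}u_\Delta$ and $v'=u(\gamma y)^{-1}u_{\Delta'}$. The element $x\in\wt G_0$ is obtained by lifting $g_\gamma(y_\Delta)g_\gamma(y)^{-1}$ near the identity and applying $u(\gamma y)^{-1}$.

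As the mesh tends to zero, $v$, $v'$, $x$ and $s_\gamma(y)^{-1}s_\gamma(y_\Delta)$ tend uniformly to the identity. So for a small mesh $A$ preserves $\cK$, the bracket is a contraction which maps $\xi$ within $\delta$ of a unimodular multiple of $\xi$, and the projection $\pi_0(v'(p))|_\cK$ moves $\xi$ by less than $\delta$. Absorb the unimodular factor in $J'$. Then \eqref{eq:m} gives
\[
\|(A-\Xi)|_\cK\|\le5\delta=1/3 .
\]
Such an operator preserves the cone $\{\eta\in\cK:\|\eta-\Xi\eta\|\le\|\Xi\eta\|\}$ and satisfies $\|\Xi A\eta\|\ge\frac12\|\Xi\eta\|$ there, because $\sqrt2/3<1/2$. The vector $\xi_1$ lies in this cone.

Now take $y=y_n$ and $\Delta=\Delta_n$. The factor $b_{\Delta'}(\gamma y_n)$ vanishes unless $\gamma y_n\in F_\theta\cap\Delta'$. So only one triple contributes, the one with $\gamma y_n=y_{n+1}$ and $\Delta'=\Delta_{n+1}$. By induction there are frames $J_n$ at $y_n$ and operators $A_j$ as above with
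\[
\pi\bigl((a^n)_{\Delta_n,\Delta_0}\bigr)J_0\xi_1=\prod_{j=1}^nb_{\Delta_j}(y_j)\;J_nA_n\cdots A_1\xi_1 .
\]
Consequently
\[
\bigl|\bigl\langle\pi\bigl((a^n)_{\Delta_n,\Delta_0}\bigr)J_0\xi_1,J_n\xi_1\bigr\rangle\bigr|\ge2^{-n-1}\prod_{j=1}^nb_{\Delta_j}(y_j).
\]

On the other hand, by \eqref{eq:xi} and \eqref{eq:frame},
\[
J_n\xi_1=\sum_j\pi\bigl(u(y_n)(d_jq)\bigr)J_n\eta_j .
\]
Apply \eqref{eq:decay} to the automorphisms $u(y_n)^{-1}\Ad g'$ with $g'\in PgP$. As $\lambda(u(y_n))$ is bounded, this gives
\[
|\langle\pi(g)J_0\xi_1,J_n\xi_1\rangle|\le Ce^{-\lambda(g)/2}\qquad(g\in G).
\]
With \eqref{eq:supp} we conclude that
\[
2^{-n-1}\prod_{j=1}^nb_{\Delta_j}(y_j)\le Ce^{-n(k\alpha-C)/2}\,\|(a^n)_{\Delta_n,\Delta_0}\|_1 .
\]
By \eqref{eq:fatou}, $r(a)\ge C^{-1}e^{k\alpha/2}$. For large $k$ this exceeds the bound \eqref{eq:upper}. By (F1) and (F2), $e_\tau L^1(G)$ is not symmetric.
\end{proof}

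\section{The Classification and Examples}

The two propositions combine to give a statement about each character separately.

\begin{thm}\label{thm:local}
Let $G$ be a Lie group with $G_0$ amenable and $G/G_0$ FC-hypercentral, and let $\tau$ be a character of $T$. If $e_\tau L^1(G_\tau)$ is symmetric, then $\tau$ is tame. If $\tau$ is tame, then every simple $L^1(G,\cA)$-module $E$ with $E(e_\tau)\neq0$ is preunitary.
\end{thm}

\begin{proof}
The group $G'=(G_\tau)^+$ forms a reduced pair with the nilradical, and its hull is $\bH(G_\tau)$. The first assertion follows from Proposition \ref{prop:neg}, since $e_\tau L^1(G')$ is a closed $*$-subalgebra of $e_\tau L^1(G_\tau)$.

Let $g_1,\dots,g_n$ represent $G_\tau/G'$. The map $F\mapsto\bigl((\delta_{g_i^{-1}}F\delta_{g_j})|_{G'}\bigr)_{i,j}$ embeds $e_\tau L^1(G_\tau,\cA)$ as a closed $*$-subalgebra of $M_n(e_\tau L^1(G',\cA))$. So the second assertion follows from Proposition \ref{prop:pos}, (F2) and Lemma \ref{lem:crit}(ii).
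\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (ii) implies (i). If $G$ is symmetric, so are $G/G_0$, $G_0$ and all $e_\tau L^1(G_\tau)$. Then (iii) follows from Theorem \ref{thm:omland}, (F2) and Theorem \ref{thm:local}.

Assume (iii). If $G_0$ were not amenable, a Levi subalgebra would contain an element $X\ne0$ with $\ad X$ diagonalisable over $\RR$. Let $f$ vanish on the radical and be dual to $X$ under the Killing form of the semisimple quotient. Then $\Ad\exp X$ fixes $f$ and has a positive eigenvalue other than $1$ on $\fg/\fg_f$. So the trivial character would not be tame. Hence $G_0$ is amenable, and (ii) follows from Theorem \ref{thm:local} and (F1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lc}]
By Lemma \ref{lem:crit}(ii) it suffices to show that $e_\kappa L^1(G_\kappa,\cA)$ is symmetric for every irreducible $\kappa:K\to U(n)$. Consider the group of pairs $(g,U)\in G_\kappa\times U(n)$ with $U\kappa(k)U^{-1}=\kappa(gkg^{-1})$ for all $k\in K$. Let $G'$ be its quotient by $\{(k,\kappa(k)):k\in K\}$. This is a central extension of $G_\kappa/K$ by the circle, and hence a Lie group. Since $G_\kappa/K$ is symmetric, $G'$ satisfies the hypotheses of Theorem \ref{thm:local}.

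Let $\chi(z)=z^{-1}$ on the circle. The map $\delta_g\mapsto U\otimes e_\chi\delta_{[g,U]}$ does not depend on the choice of $U$. On each coset of $K$ it induces a translate of the isomorphism $e_\kappa L^1(K)\cong M_n(\mathbb C)$. So it integrates to an isomorphism of Banach $*$-algebras
\[
e_\kappa L^1(G_\kappa,\cA)\cong M_n\bigl(e_\chi L^1(G',\cA)\bigr).
\]
Taking $\cA=\mathbb C$ shows that $e_\chi L^1(G')$ is symmetric. So are its closed subalgebras $e_\tau L^1(G'_\tau)$, where $\tau$ is a character of the torus $T$ of $G'$ which extends $\chi$. By Theorem \ref{thm:local} these $\tau$ are tame, and all simple modules over $e_\chi L^1(G',\cA)$ are preunitary. Now apply (F1) and (F2).
\end{proof}

\begin{cor}
A finite product of symmetric Lie groups is symmetric.
\end{cor}

\begin{proof}
The torus $T$, the groups $G_\tau$, their hulls and the spaces $\fg/\fg_f$ all decompose along a product. So condition (iii) of Theorem \ref{thm:main} passes to products.
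\end{proof}

\begin{exa}
For the connected $ax+b$ group we have $\bH=\Ad(G)$. If $f$ vanishes on $[\fg,\fg]$, then $\fg_f=\fg$. Otherwise the stabiliser of $f$ is trivial. So this group is rigidly symmetric, which answers the second question of \cite{FL}. Fendler and Leinert show that its regular convolution dominated operators are not inverse-closed. In their inversion theorem, rigid symmetry of the discretised group therefore cannot be replaced by rigid symmetry of the group itself.
\end{exa}

\begin{exa}
If $G_0$ is abelian, then $\fg_f=\fg$ for all $f$. So $G$ is rigidly symmetric exactly when $G/G_0$ is FC-hypercentral, whatever the action and the extension. This applies to $\RR^n\rtimes\Gamma$ for every linear action of a discrete nilpotent group $\Gamma$.
\end{exa}

\begin{exa}\label{ex:heis}
Let $N$ be the simply connected Heisenberg group, with $[X,Y]=Z$. Let $G=N\rtimes\ZZ^2$, where $(m,n)$ acts on the basis $X,Y,Z$ by $\operatorname{diag}(2^m,3^n,2^m3^n)$. If $f(Z)=0$, then $\fg_f=\fg$. If $f(Z)\ne0$, then the stabiliser of $f$ in $G$ lies in $N$. So every coadjoint stabiliser in $G$ acts unipotently on $\fg/\fg_f$.

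The same holds in the hull of $N\rtimes C$, for any cyclic $C\subset\ZZ^2$, because a non-trivial element of $C$ and the one-parameter group through it scale $Z$. So all the groups $N\rtimes C$ are rigidly symmetric. But $\bH(G)$ contains $\operatorname{diag}(2,\frac12,1)$, which fixes the coordinate form $Z^*$. Hence $G$ is not symmetric.
\end{exa}

\end{document}
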